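\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bF}{\mathbf F}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\sL}{\mathsf L}
\newcommand{\sV}{\mathsf V}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\ms}{\mathsf s}
\newcommand{\mt}{\mathsf t}
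\newcommand{\tH}{\widetilde H}
\newcommand{\tC}{\widetilde C}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

\title{Point counts for all fibres of the Hitchin fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma=\sum n_iC_i$ be an effective divisor on a smooth projective surface $S$ over $\F_q$, with $K_S\cdot C_i\le0$. We count the semistable sheaves with support cycle $\gamma$, for arbitrary multiplicities, singularities and characteristic. When the components and branches are defined over $\F_q$, the answer is read from the plethystic logarithm of a sum over partitions. The sum has a hook factor for each component and a Laurent polynomial for each singular point, and the latter is computed from an embedded resolution by means of Macdonald polynomials.

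In particular, we obtain the number of points of every fibre of the Hitchin fibration for $\GL_r$ in coprime degree, and the weight polynomial of every such fibre over $\C$. The proof combines an Euler product for sheaves on a multiple curve with two local rules, one for adding a smooth branch and one for blowing up.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine the number of points of an arbitrary fibre of the Hitchin fibration for $\GL_r$ over a finite field (Theorem~\ref{thm:C}). This is a case of a formula for the semistable sheaves on a surface with prescribed support cycle (Theorem~\ref{thm:B}). The singularities of the support enter through local factors that depend only on their equisingularity types (Theorem~\ref{thm:A}).

Two extreme cases were understood before. The spectral curve of the nilpotent cone is a multiple of a smooth curve, and this fibre is counted by the formulas of Schiffmann and Mellit \cite{Sch,MS,Me2}. For an integral spectral curve the count reduces to local lattice counts, which were computed for plane branches by Kivinen and Tsai \cite{KT} and by Oblomkov \cite{Ob1,Ob2}. In general the two difficulties occur together. A sheaf on a multiple curve has a generic Jordan type along each component, and several branches with different types may meet at one point. The higher-rank lattices of \cite{Ob1,Ob2} account for a single branch with semisimple type.

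\subsection{Local factors}
Let $F=\F_q$, let $z$ be a variable, and put $\ms=(q-1)(1-z)$. For a partition $\lambda$, with cells $(i,j)$, $1\le j\le\lambda_i$, and arm and leg lengths $a,l$, put
\begin{gather*}
\mt_\lambda=\prod_{(i,j)\in\lambda}(-q^{j-1}z^{i-1}),\qquad
Y_\lambda=1-(1-q^{-1})(1-z^{-1})\sum_{(i,j)\in\lambda}q^{1-j}z^{1-i},\\
N_\lambda(u)=\prod_{\square\in\lambda}(q^{a}-uz^{l+1})(q^{a+1}-u^{-1}z^{l}),\qquad N_\lambda=N_\lambda(1).
\end{gather*}
Let $\tH_\lambda[X]$ be the modified Macdonald polynomial with parameters $(q,z)$, so that $\tH_{(2)}=s_2+qs_{11}$, and define $\nabla$ by $\nabla\tH_\lambda=\mt_\lambda\tH_\lambda$. Square brackets denote plethystic substitution.

A \emph{colouring} $\bl$ of a reduced plane curve germ $C$ assigns a partition $\lambda^v$ to each branch $v$. In Section~\ref{sec:local} we define a normalized count $W_C(\bl)$ of the Cohen--Macaulay modules whose generic types are the $\lambda^v$. Let $\ell$ be a smooth germ which is not a branch of $C$. Recording the invariant flags in the restriction of a module to $\ell$ refines $W_C(\bl)$ to a homogeneous symmetric function $\bF_{C,\ell}(\bl)$. For a plane branch $A$ coloured by one row $(n)$, the value of $W$ at $z=1$ is the number $e_A(n)$ of \cite{Ob1}.

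\begin{theorem}\label{thm:A}
The following rules hold in every characteristic.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $C$ is smooth and transversal to $\ell$, then $\bF_{C,\ell}(\lambda)=\tH_\lambda$.
\item If $\ell$ has colour $\mu$, then $W_{C\cup\ell}(\bl,\mu)=\bF_{C,\ell}(\bl)[Y_\mu]$.
\item Blow up the origin. Let $E$ be the exceptional curve, $C'_p$ the germ of the strict transform at $p\in E$, and $m_v$ the multiplicity of the branch $v$. Then
\[
W_C(\bl)=\prod_v\mt_{\lambda^v}^{\,m_v}\cdot\Big(\nabla^{-1}\prod_{p\in E\cap C'}\bF_{C'_p,E}(\bl)\Big)[1].
\]
\end{enumerate}
These rules compute $W_C(\bl)$ in finitely many steps. If all branches have residue field $F$, then $W_C(\bl)$ is given by a polynomial in $\Z[q^{\pm1},z^{\pm1}]$ which depends only on the coloured equisingularity type.
\end{theorem}

\subsection{Main results}
Let $S$ be a smooth projective surface over $F$, and let $C\subset S$ be a reduced curve with irreducible components $C_i$ and normalizations $\tC_i$. We assume throughout that
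\begin{equation}\label{eq:nef}
K_S\cdot C_i\le0\qquad\text{for all }i.
\end{equation}
This holds for every curve on a del Pezzo, K3, abelian or Enriques surface. For $\gamma=\sum n_iC_i$ with $n_i\ge0$ put $T^\gamma=\prod T_i^{n_i}$ and
\[
k_i=K_S\cdot C_i+2\chi(\cO_{\tC_i}),\qquad \delta(\gamma)=\tfrac12\Big(\gamma^2+\sum_ik_in_i\Big)\in\Z .
\]
Fix a divisor $H$ with $H\cdot C_i>0$ for all $i$. A pure one-dimensional sheaf $\cE$ with support cycle $\gamma$ has slope $\chi(\cE)/(H\cdot\gamma)$. We write $\mass(\gamma,\chi)=\sum|\Aut\cE|^{-1}$, where $\cE$ runs over the semistable sheaves with cycle $\gamma$ and Euler characteristic $\chi$. If $\gcd(\chi,H\cdot\gamma)=1$, these sheaves are geometrically stable, and their moduli space $\mathcal M(\gamma,\chi)$ has $(q-1)\mass(\gamma,\chi)$ points over $F$.

We call $C$ \emph{split} if each $\tC_i$ is geometrically connected and all branches at the singular points have residue field $F$. Every curve is split over a finite extension of $F$. For split $C$, let $g_i$ be the genus of $\tC_i$, and let $\alpha_{ij}$ and $q/\alpha_{ij}$, $1\le j\le g_i$, be its Frobenius eigenvalues. A tuple of partitions $\bl=(\lambda^i)$ colours every branch of $C_i$ by $\lambda^i$. Regarding $q$ and the $\alpha_{ij}$ as variables, define
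\begin{equation}\label{eq:Z}
Z=\sum_{\bl}\ \prod_i\bigg(T_i^{|\lambda^i|}\,\mt_{\lambda^i}^{\,k_i}\,\frac{\prod_{j}N_{\lambda^i}(\alpha_{ij}^{-1})}{N_{\lambda^i}}\bigg)\prod_{p\in\operatorname{Sing}C}W_p(\bl),
\qquad
\ms\Log Z=\sum_\gamma\HH_\gamma(q,z,\alpha)\,T^\gamma,
\end{equation}
where $W_p$ is the local factor of the germ of $C$ at $p$.

\begin{theorem}\label{thm:B}
Let $C$ be split and satisfy \eqref{eq:nef}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each $\HH_\gamma$ is a Laurent polynomial with integer coefficients.
\item For every $\sigma\in\Q$, with both sums taken over the $\gamma\ne0$ such that $\sigma H\cdot\gamma\in\Z$,
\[
1+\sum_\gamma(-1)^{K_S\cdot\gamma}q^{-\delta(\gamma)}\mass(\gamma,\sigma H\cdot\gamma)\,T^\gamma
=\Exp\Big[\sum_\gamma\frac{\HH_\gamma(q,1,\alpha)}{q-1}\,T^\gamma\Big].
\]
\item In particular, if $\gcd(\chi,H\cdot\gamma)=1$, then
\[
\#\mathcal M(\gamma,\chi)(\F_q)=(-1)^{K_S\cdot\gamma}\,q^{\delta(\gamma)}\,\HH_\gamma(q,1,\alpha).
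\]
\end{enumerate}
\end{theorem}
\noindent Thus the count in (iii) is determined by the $n_i$, the $k_i$, the zeta functions of the $\tC_i$ and the equisingularity types, with the branches labelled by their components. It does not depend on the analytic moduli of the singularities, on their positions, or on the embedding of the multiple curve. Theorem~\ref{thm:general} gives a less compact formula for curves which are not split.

\begin{theorem}\label{thm:C}
Let $B$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, and let $\mathcal L$ be a line bundle with $\deg\mathcal L\ge2g-2$. Let $h$ be the Hitchin map on the moduli space of stable $\mathcal L$-twisted Higgs bundles of coprime rank $r$ and degree $d$. Let $a$ be an $\F_q$-point of the Hitchin base, with spectral divisor $\gamma$. If the support of $\gamma$ is split, then
\[
\#h^{-1}(a)(\F_q)=(-1)^{r\deg\mathcal L}\,q^{\delta(\gamma)}\,\HH_\gamma(q,1,\alpha).
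\]
For every $a$, split or not, this number is computed by Theorem~\ref{thm:general}.
\end{theorem}

\begin{corollary}\label{cor:D}
In the situation of Theorem~\ref{thm:B}\textup{(iii)} or Theorem~\ref{thm:C}, but over $\C$, the weight polynomial $\sum_{j,k}(-1)^k\dim\gr^W_jH^k_c\,u^j$ of the moduli space is obtained from the same formula by putting $q=u^2$ and $\alpha_{ij}=u$.
\end{corollary}
\noindent For an integral rational curve on a K3 surface, the Euler characteristic of the moduli space is Beauville's multiplicity in the Yau--Zaslow formula \cite{Be}. The corollary computes the corresponding number $\HH_\gamma(1,1)$ for every reducible or multiple curve with rational components.

\subsection{Method and relation with earlier work}
We first replace semistability by a positivity condition which only involves the pull-back of a sheaf to the normalization. With this condition, the count for a fixed generic type is an adelic integral times an Euler product. The same integral occurs for the zero section of $\tC\times\mathbb A^1$, where the count is known, so dividing leaves a finite product of local factors. Rule (ii) then allows us to treat exceptional curves as coloured branches, which closes the recursion. Finally, the Harder--Narasimhan filtration recovers the semistable sheaves.

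The use of positive bundles is due to Schiffmann \cite{Sch}, and our Euler product extends the factorization theorem of Mellit \cite{Me3} from nilpotent endomorphisms to arbitrary curves on surfaces. For smooth $C$ the series \eqref{eq:Z} is a twist of the series of Hausel and Rodriguez-Villegas \cite{HRV}. An induction in which exceptional curves carry partitions was used by Maulik \cite{Ma} for Euler characteristics of stable pairs. Independence of the degree has been studied by other methods in \cite{GWZ,MSh}.

The saturation map appears in \cite{Ob1}, and its fibres are described in \cite{Ob2}, where the transfer for a branch is identified with elliptic Hall operators, including $\nabla$. Lemma~\ref{lem:sat} is in substance a special case of that description, and its lifting step, which goes back to \cite{GKM}, follows \cite{Ob2}. We give a short proof because we need arbitrary residual operators. We identify $\nabla$ differently, by blowing up a multiple of a smooth curve.

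Formulas with coloured torus knot invariants as local factors were conjectured in \cite{DHS,CDDNP} for certain singular curves. Quot schemes of non-reduced nodes are studied in \cite{HJO}. We know of no earlier general formula for a non-reduced curve with singular support.

Our results concern point counts and weight polynomials. We do not prove purity, and we give no geometric meaning to $\HH_\gamma$ at $z\ne1$. We do not identify $W_C$ with the superpolynomials of \cite{Ch} for general colours. The positivity conjecture (Conjecture~P) of \cite{Ob1} is not settled here.

\subsection{External inputs and organization}
Call a vector bundle on a smooth projective curve $B$ \emph{positive} if it has no quotient of negative degree. Let $\Omega_\lambda(B)=\sum z^{\deg\mathcal V}|\Aut(\mathcal V,\theta)|^{-1}$, summed over the positive bundles with a nilpotent endomorphism whose generic Jordan blocks have sizes $\lambda'_1,\lambda'_2,\dots$. For a finite $F[\theta]$-module $M$ put
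\[
H_M[X]=\sum_{0=M_0\subseteq M_1\subseteq\dots\subseteq M}\ \prod_jX_j^{\dim M_j/M_{j-1}},
\]
the sum being over the finite chains of submodules ending at $M$. It is a symmetric function, and the $H_M$ with $\theta$ nilpotent form the modified Hall--Littlewood basis \cite[Ch.~II, III]{Mac}.

The Macdonald pairing has reproducing kernel $\Exp[XY/\ms]=\sum_\lambda\tH_\lambda[X]\tH_\lambda[Y]/N_\lambda$. For a $\lambda$-ring $R\supseteq\Q[q^{\pm1},z^{\pm1}]$, a series $A$ with constant term $1$ is \emph{$R$-admissible} if $\ms\Log A$ has coefficients in $R$. Put $R_0=\Q[q^{\pm1},z^{\pm1},\alpha^{\pm1}]$ and $R_1=\Q(q)[z^{\pm1},\alpha^{\pm1}]$. We use the following results.
\begin{enumerate}[label=(I\arabic*)]
\item \cite{Sch}, \cite[Prop.~3.1, Cor.~4.3]{Me2}. For $B$ geometrically connected of genus $g$, the series $\Omega_\lambda(B)$ is the expansion in $z$ of an explicit rational function $\Omega^g_\lambda(q,z,\alpha)$, and $N_\lambda\Omega^g_\lambda$ is a Laurent polynomial.
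\item \cite[\S5]{Me3}. Weighting each pair $(\mathcal V,\theta)$ by $H_{\mathcal V|_p}[X]$, for a rational point $p$, multiplies $\Omega_\lambda(B)$ by $\tH_\lambda[X]$. (The statement there concerns the dual bundles.)
\item \cite{Me1}. Put $\omega^g_\lambda=\prod_{j=1}^gN_\lambda(\alpha_j^{-1})/N_\lambda$. The series $\sum_\lambda\omega^g_\lambda\tH_\lambda[X_1]\cdots\tH_\lambda[X_k]$ is $R_0$-admissible. Admissibility is preserved by $\nabla^{\pm1}$, and by contraction of two alphabets under the Macdonald pairing whenever the contraction converges.
\item \cite[Lemma~5.1 and the proof of Thm.~5.2, before $X$ is specialized]{Me2}. The series $\sum_\lambda\Omega^g_\lambda\tH_\lambda[X]$ is $R_1$-admissible. Its $\ms\Log$ agrees at $z=1$ with that of $\sum_\lambda\omega^g_\lambda\tH_\lambda[X]$.
\item \cite{GHT}. With $D_\mu=-1-\ms\sum_{(i,j)\in\mu}q^{j-1}z^{i-1}$, we have
\[
\nabla\big(\Exp[X/\ms]\,\tH_\mu[X+1]\big)=\Exp[XD_\mu/\ms].
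\]
\end{enumerate}
We also use boundedness and moduli of semistable sheaves \cite{La}.

Section~\ref{sec:local} defines the local masses and Section~\ref{sec:euler} proves the Euler product. Section~\ref{sec:rules} proves the rules of Theorem~\ref{thm:A}. Section~\ref{sec:ss} passes to semistable sheaves, and Section~\ref{sec:poly} proves polynomiality and completes the proofs. Section~\ref{sec:ex} contains examples.

\subsection{Conventions}
Dimensions, degrees and intersection numbers are taken over $F$ unless another field is indicated. For commensurable subspaces, $[A:B]=\dim A/(A\cap B)-\dim B/(A\cap B)$. We write $n(\lambda)=\sum(i-1)\lambda_i$ and
\[
\tau_\lambda=q^{|\lambda|/2+n(\lambda')}z^{n(\lambda)}=(-q^{1/2})^{|\lambda|}\mt_\lambda .
\]
The operations $\Exp$ and $\Log$ treat $q,z,\alpha_{ij},T_i$ as line elements and are applied before numerical values are substituted.

If a unimodular group $G$ acts on a set with compact open stabilizers, the \emph{mass} of an invariant function $\psi$ is $\sum_{[L]}\psi(L)/\vol(G_L)$, summed over the orbits. For an equivariant map with finite fibres, a mass may be computed by summing over the fibres first. Our masses are series in $z^{\pm1}$ with coefficients in $[0,\infty]$, so they may be rearranged before they are known to be finite.

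\section{Local masses}\label{sec:local}

We define the local masses and their normalization. Both the degree of a lattice and the Haar measure depend on equations for the branches. Lemma~\ref{lem:change} computes this dependence, which accounts for the powers of $\mt_\lambda$ in Theorem~\ref{thm:A} and in \eqref{eq:Z}.

\subsection{Lattices of a given type}
Let $P=F[[x,y]]$, and let $C$ be a reduced germ with branches $f_v=0$. Let $K_v$ be the fraction field of $P/f_v$, with ring of integers $O_v$. Put $\delta_v=\dim O_v/(P/f_v)$ and $(v\cdot w)=\dim P/(f_v,f_w)$. For $c\in K_v^\times$ put $\ord_v(c)=[O_v:cO_v]$.

Let $R_v$ be the localization of $P$ at $(f_v)$. The $R_v$-module of \emph{type} $\lambda$ is $\bigoplus_lR_v/f_v^{\lambda'_l}$. Fix a colouring $\bl$, in which empty partitions are allowed. Let $V_v$ have type $\lambda^v$, and put
\[
n_v=|\lambda^v|,\qquad V=\bigoplus_vV_v,\qquad G=\Aut_P(V)=\prod_vG_v .
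\]
Let $f$ act on $V_v$ as $f_v$. We filter $V$ by $V^j=f^jV$ and write $\bar V=V/V^1$. The part of $\gr^jV$ belonging to $v$ has dimension $\lambda^v_{j+1}$ over $K_v$.

A \emph{lattice} is a finitely generated $P$-submodule $L$ which generates $V$ over the $R_v$. Equivalently, it is a compact open submodule. Let $\bar L$ be the $\prod O_v$-span of its image in $\bar V$, and put
\[
d(L)=\sum_{j\ge0}\big[\gr^jL:f^j\bar L\big].
\]
This integer is $G$-invariant. If we choose Haar measures on the $\gr^jV$ and give $V$ their product, then
\begin{equation}\label{eq:dvol}
d(L)=\log_q\vol(L)-\sum_j\log_q\vol(f^j\bar L).
\end{equation}

Lifting a uniformizer of $K_v$ gives a continuous coefficient field in $R_v/f_v^{n_v}$, and identifies $G_v$ with the centralizer of a nilpotent matrix in $\GL_{n_v}(K_v)$. Hence $G$ is unimodular. Its image in $\GL(\bar V)$ is parabolic, so it acts transitively on the $\prod O_v$-lattices of $\bar V$.

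We normalize the Haar measure without using the coefficient field. Filter $G$ by the subgroups acting trivially on $V/V^j$. Then $\gr^0G\subseteq\GL(\bar V)$, and for $j\ge1$ the group $\gr^jG=\Hom_P(V,V^j)/\Hom_P(V,V^{j+1})$ is a space of linear maps $\bar V\to\gr^jV$. Choose a $\prod O_v$-lattice $\cN\subset\bar V$. Let $\Gamma^0\subseteq\gr^0G$ be its stabilizer, and let $\Gamma^j\subseteq\gr^jG$ consist of the maps carrying $\cN$ into $f^j\cN$. For a compact open subgroup $\Gamma$ put
\[
\vol(\Gamma)=\prod_j\frac{|\gr^j\Gamma/(\gr^j\Gamma\cap\Gamma^j)|}{|\Gamma^j/(\gr^j\Gamma\cap\Gamma^j)|}.
\]
By unimodularity and transitivity, this measure does not depend on $\cN$. For a smooth branch, the lattice $\bigoplus_lP/f^{\lambda'_l}$ has $d=0$ and a stabilizer of volume $1$.

These definitions make sense when $f_v$ is any uniformizer of $R_v$.

\begin{lemma}\label{lem:change}
Replacing $f_v$ by $cf_v$, with $c\in R_v^\times$, multiplies $z^{d(L)}/\vol(G_L)$ by $(q^{-n_v^2/2}\tau_{\lambda^v})^{\ord_v(c)}$.
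\end{lemma}
\begin{proof}
Write $\lambda=\lambda^v$. The part of $f^j\bar L$ belonging to $v$ is multiplied by $c^j$, so $d(L)$ increases by $\ord_v(c)\sum_jj\lambda_{j+1}=\ord_v(c)\,n(\lambda)$. The part of $\Gamma^j$ belonging to $v$ is also multiplied by $c^j$. Thus volumes are multiplied by $q^{e\ord_v(c)}$, where
\[
e=\sum_{j\ge1}j\dim_{K_v}\gr^jG_v=\sum_{j\ge1}\operatorname{length}\Hom(V_v,f_v^jV_v)=\sum_{i,j\ge1}\lambda_i\lambda_{i+j}=\binom{n_v}2-n(\lambda').\qedhere
\]
\end{proof}

\subsection{The normalized counts}
Let $\sZ_C$ be the mass of $z^{d(L)}$. If $\ell=\{x=0\}$ is not a branch of $C$, let $\sZ_{C,\ell}[X]$ be the mass of $z^{d(L)}H_{L/xL}[X]$, where $y$ acts on $L/xL$. It is homogeneous of degree $\sum_vn_v(v\cdot\ell)$. By Lemma~\ref{lem:change}, neither mass depends on the choice of equations $f_v\in P$.

The same definitions apply at a point whose residue field has degree $e$ over $F$. Since dimensions are taken over $F$, this amounts to working over the residue field and replacing $z,X_j$ by $z^e,X_j^e$. Let $\sZ^\circ_v$ be the mass of the smooth germ $f=0$ in $\operatorname{Spec}O_v[[f]]$, coloured by $\lambda^v$. We shall see that all these masses are nonzero Laurent series in $z$.

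\begin{definition}\label{def:W}
Put
\[
\kappa_C=q^{-\sum_{v<w}n_vn_w(v\cdot w)}\prod_v\tau_{\lambda^v}^{-2\delta_v},\qquad
W_C=\frac{\kappa_C\,\sZ_C}{\prod_v\sZ^\circ_v},\qquad
\bF_{C,\ell}=\frac{\kappa_C\,\sZ_{C,\ell}}{\prod_v\sZ^\circ_v}.
\]
\end{definition}

\begin{example}\label{ex:row}
Let $A\subseteq O=F[[t]]$ be a plane branch coloured by $(n)$. Then $G=\GL_n(F((t)))$ and $\sZ^\circ=1$, and
\[
W_A((n))=q^{-n^2\delta_A}\sum_Lz^{-[O^n:L]},
\]
where $L$ runs over the $A$-submodules of $O^n$ with $OL=O^n$.
\end{example}

\section{The Euler product}\label{sec:euler}

We count the sheaves of a fixed generic type whose pull-back to the normalization is positive. Lemma~\ref{lem:euler} compares this count with $\prod_i\Omega_{\lambda^i}(\tC_i)$, and Proposition~\ref{prop:positive} evaluates the ratio. In this section $C\subset S$ need not be split.

Let $\nu\colon\tC\to C$ be the normalization, and let $K_i$ be the function field of $C_i$. Let $R_i$ be the local ring of $S$ at the generic point of $C_i$, and fix a uniformizer $f_i\in R_i$. A pure one-dimensional sheaf $\cE$ with set-theoretic support in $C$ has \emph{type} $\bl=(\lambda^i)$ if its generic stalks $V_i$ have types $\lambda^i$. Its cycle is then $\gamma=\sum n_iC_i$ with $n_i=|\lambda^i|$. Put
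\[
\bar\cE=\nu^*(\cE|_C)/\text{torsion},\qquad \deg\cE=\chi(\cE)-\sum_in_i\chi(\cO_{\tC_i}).
\]
We call $\cE$ \emph{positive} if $\bar\cE$ is positive on every component. Let $\Omega_{\bl}(C)$ be the sum of $z^{\deg\cE}/|\Aut\cE|$ over the positive sheaves of type $\bl$.

For a closed point $p\in C$, let $\sZ^f_p$ be the local mass at $p$, computed with the uniformizer $f_i$ on each branch of $C_i$.

\begin{lemma}\label{lem:euler}
For every sufficiently large finite set $\Sigma$ of closed points of $C$, there is a series $J$ such that
\[
\Omega_{\bl}(C)=J\prod_{p\in\Sigma}\sZ^f_p,\qquad
\prod_i\Omega_{\lambda^i}(\tC_i)=J\prod_{p\in\Sigma}\ \prod_{v\mid p}\sZ^\circ_v .
\]
In the second identity, a weight depending on the isomorphism class of the completed stalk at one of these $v$ may be inserted on the left and in $\sZ^\circ_v$.
\end{lemma}
\begin{proof}
\emph{Step 1. The group.} Fix $n\ge\max n_i$. Since $K_i$ is separably generated over $F$, we can choose an isomorphism of $F$-algebras $R_i/f_i^n\cong K_i[f_i]/f_i^n$. Then $V=\bigoplus V_i$ is a module over $K=\prod K_i$, and its automorphisms are the $K$-points of an algebraic group $G$, the centralizer of $f=(f_i)$.

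Let $v$ be a place of $K_i$, with uniformizer $t\in K_i$. The chosen lift of $t$ defines a continuous coefficient field $K_v\subset R_v/f_i^n$. It extends the global one, because the two agree on $F(t)$ and $K_i/F(t)$ is separable. Hence the local group $G_v$ of Section~\ref{sec:local} is $G(K_v)$.

Over a dense open subset of $C_i$, the chosen isomorphism identifies $\cO_S/f_i^n$ with $\cO_{C_i}[f_i]/f_i^n$. We take $\Sigma$ so large that this holds outside $\Sigma$ and that $\Sigma$ contains the singular points of $C$.

\emph{Step 2. Unfolding.} A pure sheaf with generic stalk $V$ is the same as a family of lattices $L=(L_p)$ in the completions of $V$, almost all of them standard. Isomorphism classes are the $G(K)$-orbits of such families. The adelic group $\mathbf G=\prod'_vG(K_v)$ acts on them, and we give it the product of the local measures. For every nonnegative $G(K)$-invariant function $\psi$,
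\begin{equation}\label{eq:unfold}
\sum_{[\cE]}\frac{\psi(\cE)}{|\Aut\cE|}=\sum_{[L]}\frac1{\vol(\mathbf G_L)}\int_{G(K)\backslash\mathbf G}\psi(gL)\,dg,
\end{equation}
where $[L]$ runs over the $\mathbf G$-orbits.

Filter $\cE$ by its intersections with the $f^jV$, and let $f^j\bar\cE$ be the image of $\bar\cE$ in $\gr^jV$, which is a vector bundle on $\tC$. Additivity of $\chi$ gives
\[
\deg\cE=\sum_pd(L_p)+\sum_j\deg(f^j\bar\cE).
\]
Fix a vector bundle $\cN$ on $\tC$ with generic fibre $\bar V$. By transitivity, each $\mathbf G$-orbit has a representative with $\bar L_p=\cN_p$ for all $p$. For such a representative, and for $\psi(\cE)=\mathbf 1[\cE\text{ positive}]\,z^{\deg\cE}$, the integral in \eqref{eq:unfold} is $z^{\sum_pd(L_p)}I$, where
\[
I=\int_{G(K)\backslash\mathbf G}\mathbf 1[g\cN\text{ positive}]\ z^{\sum_j\deg(f^jg\cN)}\,dg
\]
does not depend on $L$. Therefore $\Omega_{\bl}(C)=I\prod_p\sZ^f_p$. Put $J=I\prod_{p\notin\Sigma}\sZ^f_p$.

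\emph{Step 3. The linear model.} Apply Step~2 to the zero section of $\tC\times\mathbb A^1$, with $f$ the coordinate on $\mathbb A^1$. The group, its measure, the integral $I$ and the local factors outside $\Sigma$ are unchanged. A sheaf is now a bundle $\mathcal V$ with a nilpotent endomorphism $\theta$.

The bundle $\mathcal V$ is filtered by quotients of $\mathcal V/\theta\mathcal V$. So it has a nonzero map to a semistable bundle of negative degree if and only if $\mathcal V/\theta\mathcal V$ has one. Thus the two notions of positivity agree, and we obtain the second identity. The extra weight is $G_v$-invariant, so it can be taken out of the integral.
\end{proof}

\begin{corollary}\label{cor:smooth}
Each $\sZ^\circ_v$ is a nonzero Laurent series in $z$, and Theorem~\ref{thm:A}\textup{(i)} holds.
\end{corollary}
\begin{proof}
Apply the lemma to a line in $\mathbb P^2$ over the residue field of $v$. By (I1), the left side of the second identity is a nonzero power series with finite coefficients. All factors on the right have nonnegative coefficients, so each is a nonzero Laurent series. Inserting the weight $H_{\mathcal V|_v}[X]$ and dividing, we obtain Theorem~\ref{thm:A}(i) from (I2).
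\end{proof}

The next statement also uses the finiteness of the local masses, which is deduced from Corollary~\ref{cor:smooth} in Proposition~\ref{prop:blowup}.

\begin{proposition}\label{prop:positive}
We have
\[
(-1)^{K_S\cdot\gamma}q^{-\delta(\gamma)}\,\Omega_{\bl}(C)=\prod_i\mt_{\lambda^i}^{\,k_i}\,\Omega_{\lambda^i}(\tC_i)\prod_{p\in\operatorname{Sing}C}W_p(\bl).
\]
\end{proposition}
\begin{proof}
For a place $v$ of $K_i$ write $f_i=c_vf_v$, where $f_v$ is an equation of the branch. The divisor $\operatorname{div}(f_i)-C_i$ meets $C_i$ in degree $-C_i^2$. A local equation of $C_i$ is the product of the equations of its branches. Hence
\[
e_i:=\sum_v\ord_v(c_v)=-C_i^2+\sum_p\sum_{v\ne w}(v\cdot w),
\]
where the inner sum is over ordered pairs of branches of $C_i$ at $p$. The adjunction formula gives $e_i+2\sum_v\delta_v=k_i$.

By Lemmas~\ref{lem:euler} and~\ref{lem:change}, and since $W_p=1$ at smooth points,
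\[
\Omega_{\bl}(C)=\prod_i\Omega_{\lambda^i}(\tC_i)\,\big(q^{-n_i^2/2}\tau_{\lambda^i}\big)^{e_i}\prod_p\kappa_p^{-1}W_p .
\]
The total exponent of $\tau_{\lambda^i}$ is $k_i$. The remaining exponent of $q$ is
\[
-\tfrac12\sum_ie_in_i^2+\sum_p\sum_{v<w}n_vn_w(v\cdot w)=\tfrac12\gamma^2 ,
\]
where now all pairs of branches of $C$ occur. It remains to substitute $\tau_\lambda=(-q^{1/2})^{|\lambda|}\mt_\lambda$ and to note that $\sum k_in_i\equiv K_S\cdot\gamma$ modulo $2$.
\end{proof}

\section{Smooth branches and quadratic transforms}\label{sec:rules}

We prove the remaining rules of Theorem~\ref{thm:A}. Adding a smooth branch is a count of extensions. Blowing up replaces each lattice by its saturation, and the size of a fibre is a universal linear function of a flag count. A smooth curve determines this function.

\subsection{Adding a smooth branch}
The definition of $H_M$ gives
\begin{equation}\label{eq:coprod}
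H_M[X+Y]=\sum_{M'\subseteq M}H_{M'}[X]\,H_{M/M'}[Y].
\end{equation}
Taking $X=1$ and $Y=-1$ shows that $H_{M/M'}[-1]$ is the M\"obius function of the lattice of submodules. By M\"obius inversion, $H_M[q-1]=\sum_{M'}|M'|\,H_{M/M'}[-1]$ is the number of elements which generate $M$.

\begin{proposition}\label{prop:branch}
Theorem~\ref{thm:A}\textup{(ii)} holds.
\end{proposition}
\begin{proof}
Let $\ell=\{x=0\}$ and $V=V'\oplus V''$, where $V'$ belongs to $C$ and $V''$ has type $\mu$ along $\ell$. Put $k=\mu_1$, $O=F[[y]]$ and $K=F((y))$. A lattice $L\subset V$ is determined by its projection $L'\subset V'$, its intersection $L''=L\cap V''$, and an arbitrary $\phi\in\Hom_P(L',V''/L'')$.

Fix $L'$ and $L''$, and put $M=L'/xL'$ and $m=\dim M$. Acting by $\Aut V''$, we may assume that $\bar L''=O^k\subset K^k$, where the $l$-th coordinate comes from the summand of length $\mu'_l$.

\emph{Step 1. Reduction of $\phi$.} The module $L'$ is free of rank $m$ over $F[[x]]$. It is the cokernel of $y-A$ on $P^m$, where $A$ is a matrix over $F[[x]]$ which is nilpotent modulo $x$. So $\Hom_P(L',V''/L'')$ is the kernel of $y-A^{\mathsf T}$ on $(V''/L'')^m$.

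The operator $y-A^{\mathsf T}$ is invertible on $(V'')^m$ and on $(xV'')^m$, and $\det(y-A(0))=y^m$. Computing indices on the graded pieces of $V''$, we find that the kernel has $q^{m|\mu|}$ elements. By the snake lemma, the reduction map
\[
\Hom_P(L',V''/L'')\longrightarrow\Hom_P(L',(K/O)^k)=(M^\vee)^k,\qquad M^\vee=\Hom_O(M,K/O),
\]
is surjective. Its fibres have $q^{m(|\mu|-k)}$ elements.

\emph{Step 2. The degree.} Let $(\phi_1,\dots,\phi_k)$ be the reduction of $\phi$. Let $M_l\subseteq M^\vee$ be generated by $\phi_1,\dots,\phi_l$, and put $d_l=\dim M_l/M_{l-1}$. We have $\bar L=\bar L'\oplus\cN$, where $\cN/O^k$ is the image of $M$ in $(K/O)^k$.

The map $x^j\colon\bar V''\to\gr^jV''$ is the projection to the first $\mu_{j+1}$ coordinates. By duality, the image of $M$ in $(K/O)^l$ has dimension $\dim M_l$. Since $\vol L=\vol L'\vol L''$, formula \eqref{eq:dvol} gives
\[
d(L)=d(L')+d(L'')-\sum_{j\ge0}\dim M_{\mu_{j+1}}=d(L')+d(L'')-\sum_l\mu'_ld_l .
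\]

\emph{Step 3. The sum.} Given $M_{l-1}\subseteq M_l$, there are $q^{\dim M_{l-1}}H_{M_l/M_{l-1}}[q-1]$ choices for $\phi_l$. Using \eqref{eq:coprod}, homogeneity and $M^\vee\cong M$, we obtain
\[
\sum_\phi z^{-\sum_l\mu'_ld_l}=q^{m(|\mu|-k)}\,H_M\Big[1+(q-1)\sum_{l=1}^kq^{k-l}z^{-\mu'_l}\Big]=q^{m|\mu|}H_M[Y_\mu].
\]
Taking the mass over $(L',L'')$ gives $\sZ_{C\cup\ell}=q^{m|\mu|}\,\sZ^\circ_\ell\,\sZ_{C,\ell}[Y_\mu]$. Finally, $\kappa_{C\cup\ell}=q^{-m|\mu|}\kappa_C$.
\end{proof}

\subsection{Saturation}
Let $\Lambda$ be a free $F[[x]]$-module of rank $m$ with an endomorphism $\theta$, and put $y=x\theta$. Define
\[
\Phi(\Lambda)=\sum_Lz^{-[\Lambda:L]},
\]
where $L$ runs over the $y$-stable $F[[x]]$-submodules with $F[\theta]L=\Lambda$. Such an $L$ contains $x^{m-1}\Lambda$ by the Cayley--Hamilton theorem, so the sum is finite.

\begin{lemma}\label{lem:sat}
There is a linear form $\epsilon_m$ on the symmetric functions of degree $m$, with values in $\C[z^{\pm1}]$, such that $\Phi(\Lambda)=\epsilon_m(H_{\Lambda/x\Lambda})$ for all $(\Lambda,\theta)$.
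\end{lemma}
\begin{proof}
For a finite $F[\theta]$-module $M$ put $\sV=M[x^{\pm1}]$ and $y_0=x\theta$. A \emph{graded lattice} is a graded $F[x,y_0]$-submodule $\sL=\bigoplus_{i\ge0}L_ix^i$ of finite codimension in $M[x]$. Thus $L_i\subseteq L_{i+1}$ and $\theta L_i\subseteq L_{i+1}$. We call $\sL$ \emph{generating} if $F[\theta]L_0=M$. Its \emph{dimension vector} is $(\dim L_i)_i$.

For $M=\Lambda/x\Lambda$, the $x$-adic filtration of $\Lambda$ assigns a graded lattice $\gr L$ to each open $y$-stable submodule $L$. By Nakayama's lemma, $F[\theta]L=\Lambda$ if and only if $\gr L$ is generating.

\emph{Step 1. Surjectivity.} Let $\sL'$ and $\sL''$ be graded lattices for $M'$ and $M''$, with $\sL'$ generating. Put
\[
\cH_j=\Hom_{F[x]}(\sL'',\sV'/\sL')_j,\qquad\partial\colon\cH_j\to\cH_{j+1},\quad\partial\phi=y_0\phi-\phi y_0 .
\]
The dimension of $\cH_j$ depends only on the two dimension vectors. We claim that $\partial$ is surjective for $j\ge0$.

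In homogeneous $F[x]$-bases one sees that the residue of the trace identifies the dual of $\cH_{j+1}$ with $\Hom_{F[x]}(\sL',\sL'')_{-j-2}$. An element $\psi$ annihilates the image of $\partial$ if and only if it commutes with $y_0$. After inverting $x$, it then commutes with $\theta$. It kills $L'_0$ because it has negative degree, so $\psi=0$.

\emph{Step 2. Lifting.} Let $\sL$ be generating, and take $\sL'=\sL''=\sL$ in Step~1. We claim that there are $q^{\dim\cH_1}$ submodules $L$ with $\gr L=\sL$.

Identify $\Lambda$ with $M[[x]]$. Choose an $F[x]$-basis $e_k$ of $\sL$, with degrees $d_k$, and a graded complement $\mathsf U$ to $\sL$ in $\sV$. An $F[[x]]$-submodule $L$ with $\gr L=\sL$ has a unique basis $b_k=e_k+u_k$ with $u_k\in\mathsf U_{>d_k}$, and all choices occur. These submodules are thus parametrized by $u\in\bigoplus_{j\ge1}\cH_j$. Write $yb_k=l_k+\xi_k$ with $l_k\in L$ and $\xi_k\in\mathsf U$. Then $\xi\in\bigoplus_{j\ge2}\cH_j$, and $L$ is $y$-stable if and only if $\xi=0$.

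Suppose that $u'-u$ has lowest term $\phi\in\cH_j$. Let $1+\tilde\phi$ be the $F((x))$-linear map with $b_k\mapsto b'_k$. Then
\[
yb'_k=(1+\tilde\phi)l_k+\xi_k+(y\tilde\phi b_k-\tilde\phi l_k).
\]
The term of $l_k$ in degree $d_k+1$ is $y_0e_k$. Hence $\xi'-\xi\equiv\partial\phi$ modulo $\bigoplus_{i>j+1}\cH_i$. By Step~1, the equation $\xi=0$ can be solved one degree at a time, with $q^{\dim\cH_j-\dim\cH_{j+1}}$ choices in degree $j$. This proves the claim.

It remains to treat the number $g_{\mathbf d}(M)$ of generating graded lattices with dimension vector $\mathbf d$. Let $\mathcal U_m$ be the space of functions of $\theta\in\mathfrak{gl}_m(F)$ spanned by the coefficients of $H_M$. We must show that $g_{\mathbf d}\in\mathcal U_m$.

\emph{Step 3. All graded lattices.} Consider the conjugation-invariant functions whose Fourier transform, with respect to the trace form, is supported on nilpotent matrices. They form a space of dimension $p(m)$, the number of partitions of $m$. An invariant sum of indicator functions of subspaces, each containing a parabolic subalgebra, belongs to this space. This applies to the coefficients of $H_M$, of which $p(m)$ are linearly independent. So the space is $\mathcal U_m$.

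The same observation applies to the number $a_{\mathbf d}(M)$ of all graded lattices with dimension vector $\mathbf d$, since the conditions $\theta L_i\subseteq L_{i+1}$ hold on the parabolic subalgebra of the chain. Thus $a_{\mathbf d}\in\mathcal U_m$.

\emph{Step 4. The generating condition.} Given $\sL$, put $M'=F[\theta]L_0$ and $M''=M/M'$. The intersection $\sL'=\sL\cap\sV'$ is generating, and the image $\sL''$ in $\sV''$ has $L''_0=0$.

Conversely, fix such data $M',\sL',\sL''$. The possible $\sL$ correspond to the $F[x]$-linear lifts $\sL''\to\sV/\sL'$ of degree zero which commute with $y_0$. The lifts form a torsor under $\cH_0$, and the commutator with $y_0$ is an affine map to $\cH_1$ with linear part $\partial$. By Step~1 there are $q^c$ solutions, where $c=\dim\cH_0-\dim\cH_1$. Therefore
\[
a_{\mathbf d}(M)=\sum_{\mathbf d'+\mathbf d''=\mathbf d,\ d''_0=0}q^{c(\mathbf d',\mathbf d'')}\sum_{M'\subseteq M}g_{\mathbf d'}(M')\,a_{\mathbf d''}(M/M').
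\]
The term $\mathbf d''=0$ is $g_{\mathbf d}(M)$, and in the other terms $\dim M'<m$. By \eqref{eq:coprod}, the convolution of $\mathcal U_{m'}$ and $\mathcal U_{m-m'}$ lies in $\mathcal U_m$. Induction on $m$ completes the proof.
\end{proof}

\subsection{The blow-up formula}
\begin{proposition}\label{prop:blowup}
All local masses are Laurent series in $z$, and Theorem~\ref{thm:A}\textup{(iii)} holds.
\end{proposition}
\begin{proof}
For $p\in E\cap C'$ let $P_p$ be the completed local ring of the blow-up, and choose a local equation $x_p\in P$ of $E$. Let $V_p$ be the sum of the $V_v$ whose strict transforms pass through $p$. It is the module of Section~\ref{sec:local} for $C'_p$, with equations $f'_v=f_v/x_p^{m_v}$. We have $\ord_v(x_p)=m_v$.

A lattice $L$ generates a lattice $\Lambda=\bigoplus_p\Lambda_p$ over $\prod P_p$. Since $P_p$ maps to $O_v$, we have $\bar\Lambda=\bar L$, and so $d(L)=d(\Lambda)-[\Lambda:L]$. Let $\Phi(\Lambda)$ be the sum of $z^{-[\Lambda:L]}$ over the $L$ which generate $\Lambda$. By Lemma~\ref{lem:change},
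\begin{equation}\label{eq:blow}
\sZ_C=\prod_v\big(q^{-n_v^2/2}\tau_{\lambda^v}\big)^{m_v^2}\ \sum_{[\Lambda]}\frac{z^{d(\Lambda)}}{\vol(G_\Lambda)}\,\Phi(\Lambda),
\end{equation}
where the sum is normalized by the $f'_v$. Put $m=\sum n_vm_v$ and $M=\Lambda|_E$. Then $\dim M=m$ and $H_M=\prod_pH_{\Lambda_p/x_p\Lambda_p}$.

\emph{Step 1. The linear form.} Suppose that the line $x=0$ is transversal to all branches. Then $\Lambda$ is an $F[[x]]$-lattice stable under $\theta=y/x$, and Lemma~\ref{lem:sat} gives $\Phi(\Lambda)=\epsilon_m(H_M)$.

Take $C=\{y=0\}$, coloured by $\lambda\vdash m$. By Corollary~\ref{cor:smooth}, formula \eqref{eq:blow} reads $\sZ^\circ=q^{-m^2/2}\tau_\lambda\,\epsilon_m(\tH_\lambda)\,\sZ^\circ$. Hence $\epsilon_m(\tH_\lambda)=(-1)^mq^{\binom m2}\mt_\lambda^{-1}$. The $\tH_\lambda$ form a basis over $\C(z)$, and $\tH_\lambda[1]=1$. Therefore
\begin{equation}\label{eq:Phi}
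\Phi(\Lambda)=(-1)^mq^{\binom m2}\big(\nabla^{-1}H_M\big)[1].
\end{equation}

\emph{Step 2. Small fields.} There may be no transversal line over $F$, but there is one over $\F_{q^r}$ for all large $r$. So \eqref{eq:Phi} holds after these extensions. The coefficients of $\Phi(\Lambda)$ and of $H_M$ count the points of $F$-schemes of finite type. Clear the denominators in \eqref{eq:Phi} and take the coefficient of a power of $z$. By rationality of zeta functions, both sides then have the form $\sum_ic_i\beta_i^r$ with $\beta_i\ne0$. Two such sequences which agree for large $r$ agree for $r=1$. Thus \eqref{eq:Phi} always holds.

In particular, $\Phi$ takes finitely many values for a given colouring. Finiteness of $\sZ_C$ follows from \eqref{eq:blow}, by induction on the number of blow-ups needed to make the strict transform smooth. Finiteness of $\sZ_{C,\ell}$ follows, since $H_{L/xL}$ takes finitely many values.

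\emph{Step 3. Normalization.} Blowing up lowers $(v\cdot w)$ by $m_vm_w$ and $\delta_v$ by $\binom{m_v}2$, and it does not change $\sZ^\circ_v$. Hence
\[
\frac{\kappa_C}{\prod_p\kappa_{C'_p}}\ \prod_v\big(q^{-n_v^2/2}\tau_{\lambda^v}\big)^{m_v^2}\ (-1)^mq^{\binom m2}
=(-1)^mq^{-m/2}\prod_v\tau_{\lambda^v}^{m_v}=\prod_v\mt_{\lambda^v}^{\,m_v}.
\]
Together with \eqref{eq:blow} and \eqref{eq:Phi}, this gives the rule.
\end{proof}

\subsection{The recursion}\label{sub:rec}
Let $\varphi$ be a symmetric function. The operator $\nabla$ is self-adjoint, and multiplication by $\Exp[X/\ms]$ is adjoint to the shift $X\mapsto X+1$. Pairing (I5) with $\varphi$ therefore gives
\[
\sum_\mu\varphi[D_\mu]\,\frac{\tH_\mu[X]}{N_\mu}=\Exp[X/\ms]\,(\nabla\varphi)[X+1].
\]
Conjugate this by the involution $(X,q,z)\mapsto(-X,q^{-1},z^{-1})$. It sends $\tH_\mu$ to $\mt_\mu^{-1}\tH_\mu$, $N_\mu$ to $(qz)^{-|\mu|}\mt_\mu^{-2}N_\mu$, and $D_\mu$ to $-Y_\mu$. After rescaling $X$ we obtain
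\begin{equation}\label{eq:interp}
\Exp[X/\ms]\ \nabla\sum_\mu\varphi[Y_\mu]\,\frac{\tH_\mu[X]}{N_\mu}=(\nabla^{-1}\varphi)\Big[\frac X{qz}-1\Big].
\end{equation}
If $\varphi$ is homogeneous of degree $m$, the part of degree $m$ of the right side is $(qz)^{-m}\nabla^{-1}\varphi$. Hence rule (ii) computes $\bF_{C,\ell}(\bl)$ from the finitely many $W_{C\cup\ell}(\bl,\mu)$ with $|\mu|\le m$.

Now rule (iii) expresses $W_C$ through the $\bF_{C'_p,E}$. If $C'_p$ is smooth and transversal to $E$, rule (i) applies. Otherwise we use $W_{C'_p\cup E}$. Since $C'_p\cup E$ is the germ of the total transform, the process stops by embedded resolution.

Suppose that all branches have residue field $F$. Then the recursion uses only the tree of infinitely near points, with its multiplicities and incidences. It gives rational functions of $(q,z)$ whose denominators are products of monomials and factors $q^a-z^l$. The three rules hold over all finite extensions of $F$, so they are identities between these rational functions.

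\section{Semistable sheaves}\label{sec:ss}

Positivity and semistability are related through a bounded family of sheaves, which does not affect the coefficients of a logarithm in large degree. This gives the count for arbitrary $C$. It is the only step that uses \eqref{eq:nef}.

Put
\begin{equation}\label{eq:Zplus}
Z^+=\sum_{\bl}\ \prod_iT_i^{|\lambda^i|}\,\mt_{\lambda^i}^{\,k_i}\,\Omega_{\lambda^i}(\tC_i)\prod_{p\in\operatorname{Sing}C}W_p(\bl).
\end{equation}
Every factor is explicit, by (I1) over the constant field of $\tC_i$ and by Section~\ref{sub:rec}. For $\sigma\in\Q$ define numbers $J(\gamma,\chi)$ by
\[
\log\Big(1+\sum_\gamma(-1)^{K_S\cdot\gamma}q^{-\delta(\gamma)}\mass(\gamma,\sigma H\cdot\gamma)\,T^\gamma\Big)=\sum_\gamma J(\gamma,\sigma H\cdot\gamma)\,T^\gamma .
\]
These numbers determine the masses. If $\gcd(\chi,H\cdot\gamma)=1$, then
\[
\#\mathcal M(\gamma,\chi)(\F_q)=(-1)^{K_S\cdot\gamma}q^{\delta(\gamma)}(q-1)\,J(\gamma,\chi).
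\]

\begin{theorem}\label{thm:general}
Let $C$ satisfy \eqref{eq:nef}. Then $J(\gamma,\chi)$ is the coefficient of $T^\gamma z^d$ in $\log Z^+$, for every sufficiently large $d\equiv\chi-\sum n_i\chi(\cO_{\tC_i})$ modulo $H\cdot\gamma$.
\end{theorem}
\begin{proof}
We consider only sheaves with cycle at most $\gamma$, and we discard the monomials in $T$ which do not divide $T^\gamma$. For a class $\mathcal X$ of pure sheaves containing $0$, write $\beta$ for the cycle of $\cE$ and put
\[
Z(\mathcal X)=\sum_{\cE\in\mathcal X}(-1)^{K_S\cdot\beta}q^{-\delta(\beta)}\,\frac{T^\beta z^{\deg\cE}}{|\Aut\cE|}.
\]
By Proposition~\ref{prop:positive}, $Z^+=Z(\mathcal P)$, where $\mathcal P$ is the class of positive sheaves.

\emph{Step 1. Multiplicativity.} Suppose that all Harder--Narasimhan slopes of $\cE'$ exceed those of $\cE''$. By \eqref{eq:nef}, tensoring with $K_S$ does not raise the slope of any subsheaf of $\cE''$. Hence $\Hom(\cE',\cE''\otimes K_S)=0$, and $\Ext^2(\cE'',\cE')=0$ by Serre duality.

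An extension of $\cE''$ by $\cE'$ determines its subsheaf $\cE'$. By Riemann--Roch, the sum of $|\Aut\cE|^{-1}$ over the isomorphism classes of such extensions is
\[
\frac{|\Ext^1(\cE'',\cE')|}{|\Hom(\cE'',\cE')|\,|\Aut\cE'|\,|\Aut\cE''|}=\frac{q^{\beta'\cdot\beta''}}{|\Aut\cE'|\,|\Aut\cE''|}.
\]
Since $\delta(\beta'+\beta'')=\delta(\beta')+\delta(\beta'')+\beta'\cdot\beta''$, the series $Z$ is multiplicative for such extensions.

\emph{Step 2. Positive sheaves.} A sheaf is positive if and only if it has no nonzero map to $\nu_*\mathcal V$, for any semistable bundle $\mathcal V$ of negative degree on a component of $\tC$. So $\mathcal P$ is closed under extensions and pure quotients.

By boundedness, there are finitely many semistable sheaves up to twisting by $\cO(H)$. This twist raises the slope of $\cE$ and all slopes of the nonzero bundle $\bar\cE$. Hence there is $\sigma_0>0$ such that semistable sheaves of slope at least $\sigma_0$ are positive, while nonzero ones of slope at most $-\sigma_0$ are not.

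Let $\mathcal B$ be the class of positive sheaves whose slopes are all less than $\sigma_0$. These slopes exceed $-\sigma_0$, so $\mathcal B$ is finite. The positive sheaves are exactly the extensions of a sheaf in $\mathcal B$ by a sheaf whose slopes are all at least $\sigma_0$.

\emph{Step 3. The logarithm.} Let $\mathcal S_\sigma$ be the class of semistable sheaves of slope $\sigma$. By Steps 1 and 2,
\[
\log Z^+=\log Z(\mathcal B)+\sum_{\sigma\ge\sigma_0}\log Z(\mathcal S_\sigma).
\]
The first term is a Laurent polynomial in $z$. For large $d$, the coefficient of $T^\gamma z^d$ is therefore $J(\gamma,d+\sum n_i\chi(\cO_{\tC_i}))$. Twisting by $\cO(H)$ shows that $J(\gamma,\chi)$ depends only on $\chi$ modulo $H\cdot\gamma$.
\end{proof}

\section{Polynomiality}\label{sec:poly}

From now on $C$ is split, and $q$ and the $\alpha_{ij}$ are variables. We show that the local factors form admissible series. This allows us to replace $\Omega^g_\lambda$ by the hook factor $\omega^g_\lambda$ and to evaluate the coefficients in Theorem~\ref{thm:general}.

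For a germ with rational branches put
\[
\cK_C=\sum_{\bl}W_C(\bl)\prod_v\frac{\tH_{\lambda^v}[X_v]}{N_{\lambda^v}},\qquad
\cK_{C,\ell}=\sum_{\bl}\bF_{C,\ell}(\bl)[X]\prod_v\frac{\tH_{\lambda^v}[X_v]}{N_{\lambda^v}},
\]
where the colours of the branches vary independently.

\begin{lemma}\label{lem:adm}
The series $\cK_C$ is $R_0$-admissible.
\end{lemma}
\begin{proof}
We follow the recursion of Section~\ref{sub:rec}. If $C$ is smooth and transversal to $\ell$, then $\cK_{C,\ell}=\Exp[XX_v/\ms]$ is admissible.

Next, suppose that $\cK_{C\cup\ell}$ is admissible, and call $X$ the alphabet of $\ell$. Rule (ii) and \eqref{eq:interp} give
\[
\Exp[X/\ms]\ \nabla_X\cK_{C\cup\ell}=\big(\nabla_X^{-1}\cK_{C,\ell}\big)\big|_{X\mapsto X/(qz)-1}.
\]
The left side is admissible by (I3). In each degree in the $X_v$, the right side is polynomial in $X$. So the substitution $X\mapsto qz(X+1)$ is defined and commutes with $\Log$. Thus $\nabla_X^{-1}\cK_{C,\ell}$ is admissible, and so is $\cK_{C,\ell}$.

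Finally, rule (iii) reads
\[
\cK_C=\prod_v\nabla_{X_v}^{m_v}\Big(\nabla_X^{-1}\prod_p\cK_{C'_p,E}\Big)\Big|_{X=1},
\]
and all these operations preserve admissibility.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
The function $W_C(\bl)$ is the pairing of $\cK_C$ with $\prod_v\tH_{\lambda^v}[X_v]$. Write $\ms_k=(q^k-1)(1-z^k)$. By Lemma~\ref{lem:adm}, $\log\cK_C$ is a sum of terms $c\,p_\rho/\ms_k$, where $c\in\Q[q^{\pm1},z^{\pm1}]$ and $p_\rho$ is a nonempty product of power sums with indices divisible by $k$. The adjoint of multiplication by $p_j$ is $j\ms_j\,\partial/\partial p_j$, and $\ms_k$ divides $\ms_j$ when $k\mid j$. Hence the denominators cancel, and $W_C(\bl)\in\Q[q^{\pm1},z^{\pm1}]$.

The $N_\lambda$ and $\mt_\lambda$ are units of $\Z((q))((z))$, and the $\tH_\lambda$ are integral. Expanding in the Macdonald basis, we see that $\nabla^{\pm1}$ and $\Exp[X/\ms]$ are defined over this ring. So is the whole recursion, and the coefficients of $W_C(\bl)$ are integers.
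\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For each $i$, the series
\[
\sum_\lambda T_i^{|\lambda|}\,\mt_\lambda^{\,k_i}\,\frac{\tH_\lambda[X_i]}{N_\lambda}\prod_v\tH_\lambda[X_v]
\]
is admissible by (I3). Here $v$ runs over the branches of $C_i$ at the singular points of $C$. Contract these series with the $\cK_p$ in all alphabets $X_v$. The contraction converges because the pairing preserves degrees. By Lemma~\ref{lem:adm} and (I3), we obtain the $R_0$-admissible series
\[
\cK=\sum_{\bl}\ \prod_iT_i^{|\lambda^i|}\,\mt_{\lambda^i}^{\,k_i}\,\frac{\tH_{\lambda^i}[X_i]}{N_{\lambda^i}}\prod_pW_p(\bl).
\]
Put $A_i=\sum_\lambda\omega^{g_i}_\lambda\tH_\lambda[X_i]$ and $A_i^+=\sum_\lambda\Omega^{g_i}_\lambda\tH_\lambda[X_i]$. The contractions of $\cK$ with $\prod A_i$ and with $\prod A_i^+$ are $Z$ and $Z^+$.

(i) By (I3), $Z$ is $R_0$-admissible. Its coefficients lie in $\Z[\alpha^{\pm1}]((q))((z))$, and $\Log$ preserves this integrality.

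(ii) We use the deformation argument of \cite[Lemma~5.1]{Me2}. By (I4), $A_i^+=A_i\Exp[B_i]$, where $B_i$ has coefficients in $R_1$. For a new line element $u$, the series
\[
A_i\Exp\Big[\frac{1-u}{1-z}\,B_i\Big]
\]
is $R_1[u]$-admissible. Contracting $\cK$ with the product of these series gives a series whose $\ms\Log$ has coefficients $\HH_\gamma(u;q,z,\alpha)\in R_1[u]$. The specializations $u=1$ and $u=z$ give $Z$ and $Z^+$, and they coincide at $z=1$. Hence
\[
\ms\Log Z^+=\sum_\gamma\HH_\gamma^+T^\gamma,\qquad\HH^+_\gamma\in R_1,\qquad\HH^+_\gamma(q,1,\alpha)=\HH_\gamma(q,1,\alpha).
\]
By (I1), the denominators of $\HH^+_\gamma$ divide products of monomials and factors $q^a-z^l$. They therefore do not vanish when $q$ is a prime power.

Now
\[
\log Z^+=\sum_{k\ge1}\sum_\gamma\frac{\HH^+_\gamma(q^k,z^k,\alpha^k)}{k\,(q^k-1)(1-z^k)}\,T^{k\gamma}.
\]
Take the coefficient of $T^\gamma z^d$ for large $d$ as in Theorem~\ref{thm:general}. If $k$ divides all $n_i$, then $k\mid d$ if and only if $k\mid\chi$. We obtain
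\[
J(\gamma,\chi)=\sum_{k\mid\gamma,\ k\mid\chi}\frac{\HH_{\gamma/k}(q^k,1,\alpha^k)}{k\,(q^k-1)},
\]
which is the logarithm of the identity in (ii).

(iii) In the coprime case only $k=1$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $S$ be the projective completion of the total space of $\mathcal L$. Let $H$ be the pull-back of a divisor of degree one on $B$, which exists because $F$ is finite. By the spectral correspondence \cite{BNR,MSh}, Higgs bundles with characteristic polynomial $a$ are the pure sheaves on $S$ with cycle $\gamma$, and the two notions of stability agree.

If $C_i$ has degree $r_i$ over $B$, then $K_S\cdot C_i=r_i(2g-2-\deg\mathcal L)\le0$. Also $H\cdot\gamma=r$ is prime to $\chi=d+r(1-g)$, and $K_S\cdot\gamma\equiv r\deg\mathcal L$ modulo $2$. Apply Theorems~\ref{thm:B} and~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
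Spread out the data, an embedded resolution and the moduli space over a finitely generated subring of $\C$. After localizing this ring, the curve over each closed point is split and has the same discrete invariants. The weight polynomial of the complex moduli space equals that of a general closed fibre, defined by the weights of Frobenius.

Theorem~\ref{thm:B} applies to this fibre over all finite extensions. Its virtual multiset of Frobenius eigenvalues therefore consists of the monomials in the formula. Since $q$ has weight $2$ and $\alpha_{ij}$ has weight $1$, the result follows.
\end{proof}

\section{Examples}\label{sec:ex}

We check the formula on some fibres which are known by other means, and then compute a double curve of arithmetic genus five. Throughout, $Q=q^{-1}$ and $t=z^{-1}$.

\subsection{Nodes and smooth curves}
Rules (i) and (ii) give $W(\lambda,\mu)=\tH_\lambda[Y_\mu]$ for a node. In particular, $W((1),(1))=1+Qt\,\ms$.

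For a Kodaira fibre of type $I_2$ we have $k_1=k_2=2$ and $\delta(\gamma)=2$. Here $\HH_\gamma=((1+Qt\,\ms)^2-1)/\ms$, and the count is $2q$. This is the number of points of the fibre itself.

For a double line in $\mathbb P^2$ we have $k=-1$ and $\delta(\gamma)=1$, and \eqref{eq:Z} gives $\HH_\gamma=Qt$. The count is $1$, corresponding to the structure sheaf of the conic.

\subsection{Double cuspidal curves}
For the cusp, Example~\ref{ex:row} gives the first two of the values
\[
W_{(1)}=Q+t,\qquad W_{(2)}=Q^4+Qt(1+Q)+t^2,\qquad W_{(1,1)}=t^4+Qt(1+t)+Q^2 .
\]
The third follows because the rules of Theorem~\ref{thm:A} are unchanged when $q$ and $z$ are exchanged and all colours are transposed.

Let $C$ be a rational curve with $c$ cusps and no other singularities, with $K_S\cdot C=0$. Then $k=2$ and $\delta(2C)=4c-2$, and \eqref{eq:Z} gives
\[
\frac{\HH_{2C}}{Qt}=\frac1{t-Q}\bigg(\frac{W_{(2)}^c}{1-Q^2}-\frac{W_{(1,1)}^c}{1-t^2}\bigg)+\frac{(Q+t)^{2c}}{2(1-Q)(1-t)}-\frac{(Q^2+t^2)^c}{2(1+Q)(1+t)} .
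\]
For $c=1$ the right side is $Q+t$, and the count is $q+1$. This agrees with the fact that the stable sheaves of rank two and odd degree on a cuspidal fibre of an elliptic surface are parametrized by the fibre.

For $c=2$, for instance a curve with two cusps on a K3 surface of genus two, we obtain
\[
\#\mathcal M(2C,1)(\F_q)=2q^5+6q^4+6q^3+4q^2+q+1 .
\]
Over $\C$, this fibre of the Beauville--Mukai system has Euler characteristic $20$.

\end{document}
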